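\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Empty}[Proposition]{}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calL}{\mathscr{L}}
\newcommand{\calD}{\mathscr{D}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Zygmund's conjecture at curved points]{Zygmund's differentiation conjecture\\ at the curved points\\ of a Lipschitzian field of planes}
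\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bW_0:\R^n\to\bG(n,m)$ be Lipschitzian. Call $x$ curved if the second fundamental form of $\bW_0$ at $x$ spans $\bW_0(x)^\perp$. We prove that every Borel set $A$ satisfies
\[
\lim_{r\to0^+}\frac{\calH^m\left[A\cap\bB(x,r)\cap(x+\bW_0(x))\right]}{\boldsymbol\alpha(m)r^m}=1
\]
at almost every curved point of $A$. More generally, functions in $L\log L$ are differentiated at almost every curved point. When $n\leq m(m+1)$, a generic Lipschitzian field is curved almost everywhere. Under a weaker condition, which is generic for vector fields in $\R^3$, we obtain the same limit outside a set of radii of logarithmic density zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Foreword}

Attach to each $x\in\R^n$ an affine $m$-plane $\bW(x)$ through $x$, and average a function $f$ over the disc $\bW(x)\cap\bB(x,r)$. If the planes are parallel, the averages tend to $f(x)$ almost everywhere as $r\to0$. If they only vary continuously, Nikod\'ym's set shows that this can fail for an indicator function. Zygmund's conjecture, first posed for lines in $\R^2$, is that Lipschitzian dependence on $x$ restores convergence. Stein asked the corresponding question for singular integrals. See \cite{LL} for the history.

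For $C^\infty$ fields satisfying a curvature condition, convergence follows from the work of Nagel, Stein, and Wainger \cite{NSW} and of Christ, Nagel, Stein, and Wainger \cite{CNSW}. Real analytic fields were treated by Bourgain \cite{Bou} and by Stein and Street \cite{SS}. These arguments need much more regularity than a Lipschitzian field has.

In codimension one the problem is now settled. Long \cite{Long} proved Zygmund's conjecture for Lipschitzian fields of hyperplanes, and the planar conjecture of Stein was proved in \cite{OAI}; see also \cite{ZD}. Li and Zhang \cite{LZ} reach higher codimensions, with $n\leq2m$, under geometric hypotheses that control the nontransverse intersections of two planes. Fields of complex hyperplanes are an example. When $n>2m$, no two planes are transverse. For general Lipschitzian fields in higher codimension, the available result is De Pauw's \cite{DeP}: a Borel set has \emph{upper} density at least $2^{-n}$ along $\bW(x)$ at almost all of its points.

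We show that the one derivative provided by Rademacher's theorem suffices to exploit curvature. Here is a special case.
{\it Let $x\mapsto\bW(x)$ be a Lipschitzian field of $2$-planes in $\R^4$, $\R^5$, or $\R^6$, locally spanned by Lipschitzian vector fields $w_1,w_2$. The averages of any $f\in L\log L$ tend to $f(x)$ at almost every $x$ where the six vectors $w_i$, $D_{w_i}w_j$ span the ambient space.}
The values of the field are unrestricted, and the rank condition is generic. For lines in space we prove less.
{\it Let $v$ be a Lipschitzian unit vector field in $\R^3$ and let $A$ be Borel. At almost every $x\in A$ where $v$, $(Dv)v$, $(Dv)^2v$ are independent, $A$ has density one along the line $x+\R v(x)$, apart from a set of radii of logarithmic density zero.}

This does not settle the conjecture in codimension two or more. We prove nothing at points where the derivative of the field is degenerate, and we cannot remove the exceptional radii from the second statement.

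\section{Sketch of proof}

Let $1\leq m\leq n-1$. Let $\bW_0$ be a Lipschitzian map from an open subset of $\R^n$ to the Grassmannian $\bG(n,m)$, and put $\bW(x)=x+\bW_0(x)$. Write $P(x)$ for the orthogonal projection onto $\bW_0(x)$. Where $P$ is differentiable, define
\[
\II_x(h,w)=(D_hP(x))\,w\in\bW_0(x)^\perp,\qquad h\in\R^n,\quad w\in\bW_0(x).
\]
Its restriction to $\bW_0(x)\times\bW_0(x)$ is the second fundamental form of the field. It need not be symmetric. With $v,w$ ranging over $\bW_0(x)$, we call $x$
\begin{itemize}
\item {\bf curved} if the vectors $\II_x(v,w)$ span $\bW_0(x)^\perp$;
\item {\bf twisted} if the vectors $\II_x(v,w)$ and $\II_x(\II_x(v,w),w)$ together span $\bW_0(x)^\perp$.
\end{itemize}
The difference $\II_x(v,w)-\II_x(w,v)$ is the normal component of a Lie bracket. Thus a point is curved whenever the sections of $\bW_0$ and their first brackets span $\R^n$ there.

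All functions are Borel measurable. We abbreviate
\[
\omega_rf(x)=\fint_{\bW(x)\cap\bB(x,r)}|f-f(x)|\,d\calH^m .
\]

\begin{TheoremA}
Assume that $\bW_0$ is Lipschitzian.
\begin{enumerate}
\item If $|f|\log(2+|f|)$ is locally summable, then $\lim_{r\to0^+}\omega_rf(x)=0$ for $\calL^n$-almost every curved $x$.
\item Let $K\in C^\infty(\R^n\setminus\{0\})$ be odd and homogeneous of degree $-m$, and let $f\in L^2_{\rm loc}$. For $\calL^n$-almost every curved $x$ and all small $r$, the following limit exists:
\[
\lim_{\veps\to0^+}\int_{\bW(x)\cap\bB(x,r)\setminus\bB(x,\veps)}K(p-x)f(p)\,d\calH^m(p).
\]
\end{enumerate}
\end{TheoremA}

\begin{TheoremB}
Assume that $\bW_0$ is Lipschitzian and $f\in L^2_{\rm loc}$. For $\calL^n$-almost every twisted $x$,
\[
\lim_{\veps\to0^+}\frac1{\log(1/\veps)}\int_{\veps^2}^{\veps}\omega_rf(x)\,\frac{dr}r=0 .
\]
\end{TheoremB}

The hypotheses are generic in the following sense. Note that the exceptional set of perturbations does not depend on $f$.

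\begin{TheoremC}
Let $U:\R^n\to\Hom(\R^m,\R^{n-m})$ be Lipschitzian. For almost every affine map $\Lambda$ between the same spaces, the field $x\mapsto\operatorname{graph}(U(x)+\Lambda(x))$ is curved almost everywhere if $n\leq m(m+1)$, and twisted almost everywhere if $n\leq m+m^2(m+3)/2$.
\end{TheoremC}

The scheme is the classical one of \cite{NSW,CNSW}: a smoothing estimate at a single scale, followed by orthogonality across scales. The passage to $L\log L$ is in the spirit of Christ and Stein \cite{CS}. What is needed here is a smoothing estimate that involves no second derivative of the field.

To obtain it, we slice $\R^n$ by parallel $(n-m)$-planes transverse to the field. The planes $\bW(x)$ based on one slice foliate a neighborhood, so the average is a superposition of averages along Lipschitzian foliations with flat leaves. At frequency $\lambda$ we shorten the leaves to length $\lambda^{-2/5}$ and cut $f$ into wave packets of size $\lambda^{-7/10}$. The packets are then transported rigidly, and the roughness of the field survives only in their phases.

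At a curved point, each packet oscillates along nearly all the leaves through it, and one integration by parts suffices. At a twisted point, some packets may be nearly constant along all these leaves. We then compare two foliations. This produces an oscillatory integral whose phase has a mixed derivative that is bounded and nearly constant, but has no further regularity. We estimate it by induction on scales in \ref{osc}.

\section{Preliminaries}

\begin{Empty}[Dyadic cubes]\label{christ}
We use the following theorem of Christ \cite[Theorem 11]{Chr}. Let $\varrho$ be a continuous quasi-metric on $\R^n$ for which $\calL^n$ is doubling. There are $0<\delta<1$, $c,C>0$, and nested partitions $\calD_k$, $k\in\mathbb Z$, of almost all of $\R^n$, with the following properties. Each $Q\in\calD_k$ has $\varrho$-diameter at most $C\delta^k$, contains a $\varrho$-ball of radius $c\delta^k$, and satisfies
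\begin{equation}\label{boundary}
\calL^n\left(Q\cap\{x:\varrho(x,\R^n\setminus Q)\leq\gamma\delta^k\}\right)\leq C\gamma^c\calL^n(Q),\qquad\gamma>0 .
\end{equation}
We write $E_k$ for the conditional expectation on $\calD_k$ and put $D_k=E_k-E_{k-1}$. The Hardy--Littlewood maximal operator $M$ of $\varrho$ is bounded on $L^2$.
\end{Empty}

The induction in the next proof is modeled on Dolgopyat's method, in the form used by Dyatlov and Jin \cite{DJ}.

\begin{Empty}[Oscillatory integrals with a rough phase]\label{osc}
{\it There are absolute constants $\veps_0,C>0$ with the following property. Let $I,J$ be bounded intervals and $\Lambda\in\R\setminus\{0\}$. Let $\Psi:I\times J\to\R$ be continuous and satisfy
\[
\left|\Psi(a,b)-\Psi(a',b)-\Psi(a,b')+\Psi(a',b')-(a-a')(b-b')\right|\leq\veps_0|a-a'||b-b'| .
\]
Then the operator $T:L^2(I)\to L^2(J)$ with kernel $e^{i\Lambda\Psi}$ satisfies
\[
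\|T\|\leq C(|I||J|)^{1/2}(|\Lambda||I||J|)^{-1/4}.
\]}
\end{Empty}

\begin{proof}
Let $K$ be a large integer and $\veps_0=1/K$. By scaling and conjugation we may assume $\Lambda=1$ and $J=[0,1]$. We must show that $\|T\|\leq C|I|^{1/4}$. This is trivial if $|I|\leq1$. Otherwise we cover $I$ by $K$ subintervals whose length is a power of $K$, and so reduce to $I=[0,K^N]$.

For $0\leq j\leq N$, divide $I$ into intervals $I'$ of length $K^j$ and $J$ into intervals $J'$ of length $K^{-j}$. With $a_{I'}$ the left endpoint of $I'$, put
\begin{gather*}
F_{I'}(b)=\int_{I'}e^{i(\Psi(a,b)-\Psi(a_{I'},b))}f(a)\,da,\qquad
\|F\|_{J'}=\sup_{J'}|F|+|J'|\Lip(F|_{J'}),\\
\mathcal E_j=\sum_{I',J'}|J'|\,\|F_{I'}\|_{J'}^2 .
\end{gather*}
Then $\mathcal E_0\leq9\|f\|_2^2$ and $\mathcal E_N\geq\|Tf\|_2^2$. We claim that $\mathcal E_{j+1}\leq C_0\mathcal E_j$ with $C_0$ independent of $K$. Choosing $K\geq C_0^2$ then gives $\|T\|^2\leq9K^{N/2}$, as required.

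Fix $I''$ of length $K^{j+1}$, with children $I_0,\dots,I_{K-1}$, and fix $J'$ of length $K^{-j}$, with children $J''$. Rescale so that $|I_\nu|=1$ and $J'=[0,1]$. By hypothesis,
\[
F_{I''}(b)=\sum_{\nu<K}e^{i\nu b}G_\nu(b),\qquad G_\nu=e^{i\theta_\nu}F_{I_\nu},\qquad\Lip\theta_\nu\leq\veps_0K=1 .
\]
Hence $\Gamma^2:=\sum_\nu\|G_\nu\|_{J'}^2\leq4\sum_\nu\|F_{I_\nu}\|_{J'}^2$.

Let $[F]^2=K^{-1}\sum_{J''}\sup_{J''}|F|^2$. For $F=\sum_{\nu<K}c_\nu e^{i\nu b}$, the Sobolev inequality on each $J''$ and Parseval's identity give
\[
[F]^2\leq2\int_0^1\left(|F|^2+K^{-2}|F'|^2\right)\leq8\pi\sum_\nu|c_\nu|^2 .
\]
Write $G_\nu(b)=G_\nu(0)+\int_0^bG_\nu'$ and apply Minkowski's inequality. This yields $[\sum_\nu c_\nu e^{i\nu b}G_\nu]\leq C\Gamma$ whenever all $|c_\nu|\leq1$. The choice $c_\nu=1$ controls $F_{I''}$. The choice $c_\nu=\nu/K$ controls $K^{-1}F_{I''}'$, except for a term bounded by $K^{-1}\sum_\nu|G_\nu'|\leq\Gamma$. Therefore $K^{-1}\sum_{J''}\|F_{I''}\|_{J''}^2\leq C\Gamma^2$. Summing over $I''$ and $J'$ proves the claim.
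\end{proof}

\section{Common setting}

\begin{Empty}[Setting for the next three sections]\label{setting}
Put $d=n-m$ and write $x=(t,y)\in\R^m\times\R^d$. We call $y$ the vertical variable. Let $U:\R^n\to\Hom(\R^m,\R^d)$ be $C^1$ and compactly supported, with $U(0)=0$. Put
\[
L(v)=D_{(v,0)}U(0),\qquad L'(e)=D_{(0,e)}U(0),\qquad\Phi_s(x)=x+(s,U(x)s).
\]
We assume one of the following, where $v,w$ range over $\R^m$.
\begin{itemize}
\item \emph{Curved case.} The vectors $L(v)w$ span $\R^d$.
\item \emph{Twisted case.} The vectors $L(v)w$ and $L'(L(v)w)w$ span $\R^d$.
\end{itemize}
Constants $c,C$ may depend on $U$. A small $r_0>0$ will be fixed in \ref{smoothing}, and $o(1)$ refers to $r_0\to0$. For $|s|\leq r_0$, the map $\Phi_s$ is a diffeomorphism with Jacobian $1+O(|s|)$.
\end{Empty}

\begin{Empty}[A quasi-metric]\label{metric}
Let $\varrho_0(x,x')=|t'-t|+|y'-y-U(x)(t'-t)|^{1/2}$. Since $U$ is bounded and Lipschitzian, $|U(x)-U(x')|\leq C\varrho_0(x,x')$. It follows that $\varrho_0(x',x)\leq C\varrho_0(x,x')$. The identity
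\begin{multline*}
y''-y-U(x)(t''-t)=\big[y''-y'-U(x')(t''-t')\big]\\
+\big[y'-y-U(x)(t'-t)\big]+(U(x')-U(x))(t''-t')
\end{multline*}
gives the quasi-triangle inequality. So $\varrho(x,x')=\varrho_0(x,x')+\varrho_0(x',x)$ is a quasi-metric. Its balls of radius $r$ have measure comparable to $r^{m+2d}$, and $\varrho(x,\Phi_sx)\leq C|s|$.

We apply \ref{christ} to $\varrho$. For $Q\in\calD_k$, let $Q^*$ be the union of the members of $\calD_k$ within distance $C\delta^k$ of $Q$. We take $C$ so large that $\Phi_s^{\pm1}(Q)\subset Q^*$, up to a null set, for $|s|\leq\min\{\delta^k,r_0\}$. Then $\calL^n(Q^*)\leq C\calL^n(Q)$, and the sets $Q^*$ of one generation have bounded overlap.
\end{Empty}

\begin{Empty}[Rescaling]\label{rescale}
Given $|x_1|\leq r_0$ and $0<r\leq r_0$, define
\[
\Theta(t,y)=x_1+(rt,\,rU(x_1)t+r^2y),\qquad V=r^{-1}\left(U\circ\Theta-U(x_1)\right).
\]
Then $\Phi_{rs}(\Theta x)=\Theta(x+(s,V(x)s))$. We have $V(0)=0$, and $|D_tV|\leq C$ and $|D_yV|\leq Cr$ everywhere. On any fixed bounded set,
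\[
D_tV=L+o(1),\qquad D_yV=r(L'+o(1)).
\]
If $x_1\in Q\in\calD_k$ and $r=\delta^k$, then $\Theta^{-1}(Q^*)\subset\bB(0,R)$, with $R$ depending only on $U$. Moreover,
\[
\varrho_0(\Theta x,\Theta x')=r\left(|t'-t|+|y'-y-V(x)(t'-t)|^{1/2}\right).
\]
Hence $\Theta^{-1}$ maps each member of $\calD_{k+j}$ contained in $Q^*$ to a set of Euclidean diameter at most $C\delta^j$.
\end{Empty}

\begin{Empty}[The foliation based on a slice]\label{foliation}
Let $t\in\R^m$ and $p=(\tau,z)\in\R^n$ range over fixed bounded sets. For small $r_0$, the equation
\[
y+V(t,y)(\tau-t)=z
\]
has a unique solution $y$. Define $V_t(p)=V(t,y)$. This is the slope of the plane through $p$ whose base point lies in $\{t\}\times\R^d$. In particular, $V_t$ is constant along that plane.

By the implicit function theorem, $y$ is a bounded $C^1$ function of $(t,p)$ with bounded derivatives, and $D_zy=\mathrm{id}+O(r)$. Consequently,
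\begin{equation}\label{Vt}
|V_t|\leq C,\qquad|D_pV_t|\leq Cr,\qquad D_tV_t=L+o(1),\qquad D_zV_t=r(L'+o(1)).
\end{equation}
\end{Empty}

\section{Smoothing}

We write frequencies as $\zeta=(\eta,\xi)\in\R^m\times\R^d$.

\begin{Proposition}\label{smoothing}
If $r_0$ is small enough, the following holds for every $V$ as in \ref{rescale}. Let $\psi(x,s)$ be measurable, $1$-Lipschitzian in $s$, and supported in $|x|\leq R$, $|s|\leq1$. Put
\[
Af(x)=\int\psi(x,s)f(x+(s,V(x)s))\,ds .
\]
If $\lambda\geq1$ and $\hat f$ is supported in $\{\lambda\leq|\xi|\leq4\lambda\}$, then
\[
\|Af\|_2\leq C\mu^{-1/80}\|f\|_2,
\]
where $\mu=\lambda$ in the curved case and $\mu=r\lambda$ in the twisted case.
\end{Proposition}

\begin{proof}
Since $A$ is bounded on $L^2$, we may assume that $\mu$ is large and that $\hat f$ has compact support. Note that $r\lambda\leq\mu\leq\lambda$.

By \ref{setting}, there are finitely many pairs of unit vectors $(v,w)$ such that every $\xi$ satisfies, for one of these pairs,
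\[
\text{(a)}\quad|\xi\cdot L(v)w|\geq c|\xi|\qquad\text{or}\qquad\text{(b)}\quad|\xi\cdot L'(L(v)w)w|\geq c|\xi| .
\]
In the curved case only (a) is needed. Splitting $\hat f$ into finitely many pieces, we may assume that one alternative holds, with one pair, throughout its support. Put
\[
\ell=\mu^{-2/5},\qquad h=\mu^{-7/10}.
\]

We will use the following remark twice. If $Y$ is a $C$-Lipschitzian vector field on a set $S$ and $|\sigma|\leq\ell$, then $p\mapsto p+\sigma Y(p)$ is $2$-bi-Lipschitzian. Apply this to convex combinations of two bounded such fields $Y_0,Y_1$. The fundamental theorem of calculus gives
\begin{equation}\label{freeze}
\|G(p+\sigma Y_1(p))-G(p+\sigma Y_0(p))\|_{L^2(S)}\leq C\ell\sup|Y_1-Y_0|\,\|\nabla G\|_{L^2(S^+)},
\end{equation}
where $S^+$ is the $C\ell$-neighborhood of $S$. If $Y_1-Y_0$ is vertical, only the vertical gradient appears.

\smallskip
\textsc{Step 1. Shortening the leaves.}
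Fix $0\leq\chi\in C_c^\infty(-1,1)$ with integral $1$, and put $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$. Define
\[
X_t(p)=(w,V_t(p)w),\qquad B_tf(p)=\int\chi_\ell(\sigma)f(p+\sigma X_t(p))\,d\sigma .
\]
If $x=(t,y)$ and $p=x+(s,V(x)s)$, then $V_t(p)=V(x)$. So replacing $f$ by $B_tf$ in the formula for $Af(x)$ amounts to mollifying $\psi(x,\cdot)$ in the direction $w$. This changes $\psi$ by at most $\ell$. Apply the Cauchy--Schwarz inequality and, for fixed $t$, change variables from $(s,y)$ to $p$. We obtain
\[
\|Af\|_2^2\leq C\int_{|t|\leq R}\|B_tf\|_{L^2(\Omega)}^2\,dt+C\ell^2\|f\|_2^2
\]
for a fixed ball $\Omega$. Let $\Omega'$ be its $1$-neighborhood. All points considered below lie in a fixed bounded set, on which \eqref{Vt} holds.

\smallskip
\textsc{Step 2. Wave packets.}
Fix a Schwartz function $\varphi$ on $\R^n$ with $|\varphi|\geq1$ on $\bB(0,1)$ and $\hat\varphi$ supported in $\bB(0,1)$. Put
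\[
f_\zeta(p)=h^{-n/2}\int f(p+q)\varphi(q/h)e^{-i\zeta\cdot q}\,dq .
\]
Then $\int\|f_\zeta\|_2^2\,d\zeta=C\|f\|_2^2$. The spectrum of $f_\zeta$ lies in that of $f$ and in $\bB(\zeta,1/h)$.

For $|q|\leq h$, the vector $X_t(p+q)-X_t(p)$ is vertical and has length at most $Crh$. By \eqref{freeze}, the functions
\[
p\mapsto B_tf(p+q)\qquad\text{and}\qquad p\mapsto\int\chi_\ell(\sigma)f(p+q+\sigma X_t(p))\,d\sigma
\]
differ in $L^2(\Omega')$ by at most $C\ell rh\lambda\|f\|_2\leq C\mu^{-1/10}\|f\|_2$. Average the squared norms over $|q|\leq h$, insert the weight $|\varphi(q/h)|^2$, and apply Plancherel's theorem in $q$. This gives
\[
\|B_tf\|_{L^2(\Omega)}^2\leq C\int\|B_tf_\zeta\|_{L^2(\Omega')}^2\,d\zeta+C\mu^{-1/5}\|f\|_2^2 .
\]
It therefore suffices to prove, for each $\zeta$,
\begin{equation}\label{goal}
\int_{|t|\leq R}\|B_tf_\zeta\|_{L^2(\Omega')}^2\,dt\leq C\mu^{-1/40}\|f_\zeta\|_2^2 .
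\end{equation}

Fix $\zeta=(\eta,\xi)$ with $f_\zeta\neq0$. Since $h\lambda$ is large, $|\xi|$ is comparable to $\lambda$, and $\xi$ satisfies (a) or (b) with a smaller $c$. Write $f_\zeta(p)=e^{i\zeta\cdot p}G(p)$, so that $\|\nabla G\|_2\leq h^{-1}\|G\|_2$. With $N_t=\zeta\cdot X_t$,
\begin{equation}\label{model}
|B_tf_\zeta(p)|=\left|\int\chi_\ell(\sigma)e^{i\sigma N_t(p)}G(p+\sigma X_t(p))\,d\sigma\right| .
\end{equation}
The function $N_t$ is constant on each segment $\sigma\mapsto p+\sigma X_t(p)$, and $|D_pN_t|\leq Cr\lambda$.

\smallskip
\textsc{Step 3. Alternative} (a).
Put $H=|G|+h|\nabla G|$. Since $h\leq\ell$, an integration by parts bounds \eqref{model} by
\[
C\min\left\{1,\frac1{h|N_t(p)|}\right\}\fint_{-\ell}^{\ell}H(p+\sigma X_t(p))\,d\sigma .
\]
Square, and change variables from $p$ to $p+\sigma X_t(p)$. This leaves $N_t$ unchanged. So the left side of \eqref{goal} is at most
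\[
C\int_{(\Omega')^+}H(p)^2\int_{|t|\leq R}\min\left\{1,\frac1{h|N_t(p)|}\right\}^2dt\,dp .
\]
By \eqref{Vt} and (a), if $r_0$ is small, the derivative of $t\mapsto N_t(p)$ in the direction $v$ has constant sign and modulus at least $c\lambda$. The inner integral is thus at most $C/(h\lambda)\leq C\mu^{-3/10}$. This proves \eqref{goal}.

\smallskip
\textsc{Step 4. Alternative} (b).
Now $\mu=r\lambda$. Tile $\Omega'$ by Euclidean cubes $S$ of side $\ell$. On a cube with center $p_0$, replace $X_t(p)$ by $\bar X_t=X_t(p_0)$ in the argument of $G$, leaving the phase as it is. By \eqref{freeze}, the total error in $L^2$ is at most $C\ell^2h^{-1}\|G\|_2=C\mu^{-1/10}\|G\|_2$. We are left with the contractions
\[
S_tG(p)=\mathbf 1_S(p)\int\chi_\ell(\sigma)e^{i\sigma N_t(p)}G(p+\sigma\bar X_t)\,d\sigma ,
\]
which involve only the values of $G$ on $S^+$. We claim that, for $t_0$ and $t_1=t_0+\vartheta v$ in $\bB(0,R)$ with $\vartheta\neq0$,
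\begin{equation}\label{pair}
\|S_{t_0}S_{t_1}^*\|\leq C|\vartheta|^{-3/4}\mu^{-1/20}.
\end{equation}
Granting this, integrate over any chord of $\bB(0,R)$ parallel to $v$:
\[
\left\|\int S_t^*S_t\,dt\right\|^2\leq\iint\|S_{t_0}S_{t_1}^*\|\,dt_0\,dt_1\leq C\mu^{-1/20}.
\]
Integrating over the chords and summing over $S$ gives \eqref{goal}.

It remains to prove \eqref{pair}. By \eqref{Vt},
\[
\bar X_{t_1}-\bar X_{t_0}=\vartheta\,(0,e),\qquad e=L(v)w+o(1).
\]
By (b), $|e|$ is comparable to $1$. Both operators act separately on each $2$-plane parallel to $\bar X_{t_0}$ and $(0,e)$. Fix such a plane through a point $p_1\in S$, with coordinates
\[
p=p_1+\tau\bar X_{t_0}+a\,(0,e).
\]
On $S$ we have $|\tau|,|a|\leq C\ell$. Define $\nu_j(a)=N_{t_j}(p_1+a(0,e))$ for $j=0,1$. For $p\in S$ we have $N_t(p)=N_t(p-\tau X_t(p))$ and $|X_t(p)-\bar X_t|\leq C\ell$. Hence
\[
N_{t_0}(p)=\nu_0(a)+O(\mu\ell^2),\qquad N_{t_1}(p)=\nu_1(a-\vartheta\tau)+O(\mu\ell^2).
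\]
Dropping these errors changes the operators by $O(\mu\ell^3)=O(\mu^{-1/5})$ in norm, which is acceptable.

Use the coordinates $(\tau,a)$ for the output of $S_{t_0}S_{t_1}^*$. For the input, use $(\tau',b)$, where $b=a'-\vartheta\tau'$. The two lines through these points meet at time $T=(a-b)/\vartheta$. Apart from the two indicator functions of $S$, the kernel is
\[
|\vartheta|^{-1}\chi_\ell(T-\tau)\chi_\ell(T-\tau')\,e^{i\left[(T-\tau)\nu_0(a)-(T-\tau')\nu_1(b)\right]},
\]
and all four variables are $O(\ell)$.

Fix $\tau,\tau'$. By Fourier inversion, the product of the two cutoffs is a superposition of exponentials $e^{i\omega T}$, with total mass at most $C\ell^{-2}$. Each exponential is a product of unimodular functions of $a$ and of $b$. Up to functions of $a$ alone or of $b$ alone, the remaining phase is $\Lambda\Psi$, where
\[
\Psi(a,b)=\frac{b\,\nu_0(a)+a\,\nu_1(b)}{2\kappa},\qquad\Lambda=-\frac{2\kappa}\vartheta,\qquad\kappa=r\,\xi\cdot L'(L(v)w)w .
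\]
By (b) and \eqref{Vt}, $|\kappa|$ is comparable to $\mu$ and $\nu_j'=\kappa(1+o(1))$. So $\Psi$ satisfies the hypothesis of \ref{osc} if $r_0$ is small. For fixed $\tau,\tau'$, the operator norm is therefore at most
\[
C|\vartheta|^{-1}\ell^{-2}\cdot\ell\,\left(\mu\ell^2/|\vartheta|\right)^{-1/4}.
\]
Integration in $\tau$ and $\tau'$ contributes a factor $C\ell$. Since $\mu\ell^2=\mu^{1/5}$, we obtain \eqref{pair}.
\end{proof}

\begin{Empty}[Definition of $A_k$]\label{Ak}
From now on $r_0$ is fixed, and we consider only $k\geq1$ with $\delta^k\leq r_0$. Let $\psi_k(x,s)$ be supported in $|x|\leq r_0$, $|s|\leq\delta^k$, and satisfy
\[
|\psi_k|+\delta^k|\nabla_s\psi_k|\leq C\delta^{-km}.
\]
Put $A_kf(x)=\int\psi_k(x,s)f(\Phi_sx)\,ds$. These operators are uniformly bounded on every $L^p$, $1\leq p\leq\infty$. By \ref{metric},
\begin{equation}\label{low}
|A_kE_lf|\leq CMf\qquad\text{for }l\leq k .
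\end{equation}
\end{Empty}

\begin{Corollary}\label{decay}
For $j\geq0$, the $L^2$ operator norm of $A_k(1-E_{k+j})$ is at most $C\delta^{cj}$ in the curved case, and at most $C\delta^{cj-k}$ in the twisted case. In the curved case, if also $|\nabla_x\psi_k|\leq C\delta^{-km}$, then $\|(1-E_{k+j})A_k\|\leq C\delta^{cj}$.
\end{Corollary}

\begin{proof}
It suffices to estimate these operators from $L^2(Q^*)$ to $L^2(Q)$, for $Q\in\calD_k$ meeting $\bB(0,r_0)$. Rescale as in \ref{rescale}, with $r=\delta^k$. On $\bB(0,R)$, the operator $A_k$ becomes a bounded multiple of an operator $A$ as in \ref{smoothing}.

Let $P_\lambda$ be vertical convolution with $\lambda^d\phi(\lambda\,\cdot)$, where $\hat\phi\in C_c^\infty(\bB(0,2))$ equals $1$ on $\bB(0,1)$. Summing \ref{smoothing} over dyadic frequencies gives $\|A(1-P_\lambda)\|\leq C\mu^{-1/80}$. The kernel of $AP_\lambda$ is
\[
\psi(x,\tau-t)\,\lambda^d\phi\big(\lambda(y+V(x)(\tau-t)-z)\big),
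\]
which is $C\lambda^{d+1}$-Lipschitzian in $(\tau,z)$. The rescaled function $g=\mathbf 1_{Q^*}(1-E_{k+j})f$ is a sum of disjointly supported pieces, each of mean zero and with support of diameter at most $C\delta^j$. Hence
\[
|AP_\lambda g|\leq C\lambda^{d+1}\delta^j\|g\|_1\leq C\lambda^{d+1}\delta^j\|g\|_2 .
\]
The first assertion follows with $\lambda=\delta^{-j/(d+2)}$.

Under the additional hypothesis, the kernel is also $C\lambda^{d+1}$-Lipschitzian in $x\in\bB(0,R)$. So for any $g$ supported in $\bB(0,R)$, the oscillation of $AP_\lambda g$ on each rescaled member of $\calD_{k+j}$ in $Q$ is at most $C\lambda^{d+1}\delta^j\|g\|_2$. The same $\lambda$ gives the second assertion.
\end{proof}

\section{Maximal inequalities}

In this section $\psi_k\geq0$, and we write $A_*f=\sup_k|A_kf|$.

\begin{Proposition}\label{max}
In the curved case, $\|A_*f\|_2\leq C\|f\|_2$ and
\[
\calL^n\{A_*f>1\}\leq C\int|f|\log(2+|f|)\,d\calL^n .
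\]
\end{Proposition}

\begin{proof}
For $J\geq0$, by \ref{decay} and the orthogonality of the $D_l$,
\begin{equation}\label{tail}
\Big\|\sup_k|A_k(1-E_{k+J})f|\Big\|_2\leq\sum_{j>J}\Big(\sum_k\|A_kD_{k+j}f\|_2^2\Big)^{1/2}\leq C\delta^{cJ}\|f\|_2 .
\end{equation}
The case $J=0$ and \eqref{low} prove the first assertion.

For the second, assume that $f\geq0$ and that the integral is finite. Put
\[
f_1=f\mathbf 1_{\{f\leq2\}},\qquad f_i=f\mathbf 1_{\{2^{i-1}<f\leq2^i\}}\quad(i\geq2),\qquad F=\sum_ii\,f_i .
\]
It suffices to bound the measure by $C\|F\|_1$. Fix an integer $N$ with $\delta^{cN}\leq1/2$. By \eqref{tail},
\begin{equation}\label{p1}
\sum_i\Big\|\sup_k|A_k(1-E_{k+Ni})f_i|\Big\|_2\leq C\sum_i2^{-i/2}\|f_i\|_1^{1/2}\leq C\|F\|_1^{1/2}.
\end{equation}

Consider the maximal cubes $Q\in\bigcup_{q\in\mathbb Z}\calD_q$ on which the mean of $F$ exceeds $1$. These means are at most $C$, and $F\leq1$ almost everywhere off these cubes. The set $Z=\bigcup Q^*$ has measure at most $C\|F\|_1$. Write
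\[
f_i=g_i+\sum_Qb_{i,Q},\qquad b_{i,Q}=\mathbf 1_Q\Big(f_i-\fint_Qf_i\Big).
\]
Then $0\leq g_i\leq C/i$ and $\|g_i\|_1=\|f_i\|_1$. By positivity, the first assertion, Doob's inequality, and the Cauchy--Schwarz inequality,
\begin{equation}\label{p2}
\sum_i\Big\|\sup_kA_kE_{k+Ni}\,g_i\Big\|_2\leq C\sum_i\big(\|f_i\|_1/i\big)^{1/2}\leq C\|F\|_1^{1/2}.
\end{equation}

Finally, let $Q\in\calD_q$ be one of the maximal cubes. The function $A_kE_{k+Ni}b_{i,Q}$ vanishes identically if $k+Ni\leq q$, and it vanishes off $Q^*$ if $k\geq q$. Fewer than $Ni$ values of $k$ remain. Hence
\begin{equation}\label{p3}
\sum_{i,Q,k}\|A_kE_{k+Ni}b_{i,Q}\|_{L^1(\R^n\setminus Z)}\leq C\sum_ii\|f_i\|_1=C\|F\|_1 .
\end{equation}
Apply Chebyshev's inequality to \eqref{p1}, \eqref{p2}, and \eqref{p3}.
\end{proof}

\begin{Proposition}\label{cesaro}
For $K$ a power of $2$ with $\delta^K\leq r_0$, put $\bar A_K=K^{-1}\sum_{K\leq k<2K}A_k$. In the twisted case, $\|\sup_K|\bar A_Kf|\,\|_2\leq C\|f\|_2$.
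\end{Proposition}

\begin{proof}
By \ref{decay}, there is an integer $N\geq2$ such that $\|\bar A_K(1-E_{NK})\|\leq C\delta^K$. With \eqref{low}, this gives
\[
\Big\|\sup_K|\bar A_Kf|\Big\|_2^2\leq C\|Mf\|_2^2+C\sum_K\|(E_{NK}-E_K)f\|_2^2+C\sum_K\delta^{2K}\|f\|_2^2 .
\]
As $K$ runs over the powers of $2$, the intervals $(K,NK]$ have bounded overlap. So the middle sum is at most $C\|f\|_2^2$.
\end{proof}

\section{Singular integrals}

\begin{Proposition}\label{singular}
In the curved case, assume that each $\psi_k$ in \ref{Ak} is odd in $s$ and satisfies $|\nabla_x\psi_k|\leq C\delta^{-km}$. For $f\in L^2$, the series $\sum_kA_kf$ converges almost everywhere, and
\[
\Big\|\sup_K\Big|\sum_{k\leq K}A_kf\Big|\,\Big\|_2\leq C\|f\|_2 .
\]
\end{Proposition}

\begin{proof}
By oddness, $A_k1=0$. The adjoint is
\[
A_k^*g(p)=\int\overline{\psi_k}(\Phi_s^{-1}p,s)\,g(\Phi_s^{-1}p)\,|\det D\Phi_s^{-1}(p)|\,ds .
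\]
Here $|\Phi_s^{-1}p-p|\leq C\delta^k$, and the Jacobian is $1+O(\delta^k)$. So oddness also gives $|A_k^*1|\leq C\delta^k$.

Let $0\leq l\leq k$, let $g$ be constant on each member of $\calD_l$, and let $Q\in\calD_l$. At points of $Q$ whose distance to $\R^n\setminus Q$ exceeds $C\delta^k$, we have $A_kg=0$ and $|A_k^*g|\leq C\delta^k|g|$. On the rest of $Q$, both functions are bounded by $C\sup_{Q^*}|g|$. By \eqref{boundary},
\[
\|A_kE_l\|+\|E_lA_k\|\leq C\delta^{c(k-l)}.
\]

For this proof only, redefine $D_0=E_0$ and $D_l=0$ for $l<0$. The last estimate and \ref{decay} give
\[
\|D_{k+i}A_kD_{k+j}\|\leq C\delta^{c(|i|+|j|)},\qquad i,j\in\mathbb Z .
\]
For fixed $i,j$, the partial sums of $\sum_kD_{k+i}A_kD_{k+j}f$ form a martingale, with $L^2$ norm at most $C\delta^{c(|i|+|j|)}\|f\|_2$. It converges almost everywhere, and its maximal function obeys the same bound by Doob's inequality. Summing over $i$ and $j$ proves the estimate. Convergence follows by dominated convergence in $(i,j)$.
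\end{proof}

\section{Proof of the theorems}

\begin{Empty}[Reduction to the common setting]\label{reduction}
The assertions of Theorems A and B at a point $x$ involve the field only through $\bW_0(x)$. For each $\veps>0$ there is a $C^1$ map into $\Hom(\R^n,\R^n)$ that has the same value and derivative as $P$ outside a set of measure $\veps$ \cite[\S6.6.1]{EG}. Compose it with a smooth retraction onto the manifold of orthogonal projections of rank $m$. This gives a $C^1$ field, on a neighborhood of the coincidence set, with the same value and derivative as $\bW_0$ on that set. We may therefore assume that $\bW_0$ is $C^1$.

By Lindel\"of's theorem, it suffices to prove the conclusions almost everywhere near a given curved, or twisted, point. After an isometry, that point is $0$ and $\bW_0(0)=\R^m\times\{0\}$. Near $0$, the plane $\bW_0(x)$ is the graph of $U(x)$, for a compactly supported $C^1$ map $U$. Since $U(0)=0$, we have $\II_0(h,w)=(D_hU(0))w$. So we are in the corresponding case of \ref{setting}. We decrease $r_0$ so that the graph representation holds on $\bB(0,r_0)$. We may also assume that $f$ has compact support.
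\end{Empty}

\begin{proof}[Proof of Theorem A]
(1) Take
\[
\psi_k(x,s)=\mathbf 1_{\bB(0,r_0)}(x)\,\delta^{-km}\psi(\delta^{-k}s),
\]
where $0\leq\psi\in C_c^\infty(\bB(0,1))$ equals $1$ on $\bB(0,1/2)$. Let $g$ be continuous with compact support. For $|x|\leq r_0$ and $\delta^{k+1}<2r\leq\delta^k$,
\begin{equation}\label{density}
\omega_rf(x)\leq\omega_rg(x)+|f-g|(x)+CA_k|f-g|(x).
\end{equation}
The first term tends to $0$ with $r$. By \ref{max}, for each $\alpha>0$,
\[
\calL^n\Big(\bB(0,r_0)\cap\Big\{\limsup_{r\to0^+}\omega_rf>C\alpha\Big\}\Big)\leq C\int\frac{|f-g|}\alpha\log\Big(2+\frac{|f-g|}\alpha\Big)\,d\calL^n .
\]
The right side can be made arbitrarily small by the choice of $g$.

(2) Let $\beta\in C^\infty(\R)$ equal $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. Let $\theta\in C_c^\infty(\bB(0,r_0))$ equal $1$ near $0$. With $\sigma=(s,U(x)s)$, take
\[
\psi_k(x,s)=\theta(x)\,K(\sigma)\left[\beta(\delta^{-k}|\sigma|)-\beta(\delta^{-k-1}|\sigma|)\right]\det\left(\mathrm{id}+U(x)^*U(x)\right)^{1/2}.
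\]
These kernels satisfy the hypotheses of \ref{singular}. The partial sums of $\sum_kA_kf$ telescope to smoothly truncated singular integrals, which therefore converge at almost every $x$ near $0$.

Replacing the smooth inner truncation by a sharp one at a comparable radius $\veps$ changes the kernel by an odd function. That function is bounded by $C\veps^{-m}$ and supported in $|\sigma|\leq C\veps$. So the integral changes by at most $C\omega_{C\veps}f(x)$, which tends to $0$ by (1). Also by (1), $f$ is summable on small discs of $\bW(x)$ around $x$, so the outer truncation does not affect convergence.
\end{proof}

\begin{proof}[Proof of Theorem B]
Integrate \eqref{density} over $\veps^2\leq r\leq\veps$ against $dr/r$. The relevant values of $k$ lie in at most three blocks $[K,2K)$, with $K$ a power of $2$ comparable to $\log(1/\veps)$. Hence, on $\bB(0,r_0)$,
\[
\limsup_{\veps\to0^+}\frac1{\log(1/\veps)}\int_{\veps^2}^\veps\omega_rf\,\frac{dr}r\leq|f-g|+C\sup_K\bar A_K|f-g| .
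\]
By \ref{cesaro}, the right side has $L^2$ norm at most $C\|f-g\|_2$. This can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem C]
Being curved, or twisted, is a condition on the $1$-jet of the slope. In each case the jets that fail it form the zero set of a real analytic function, namely a Gram determinant. We check that this function is not identically zero, using jets with value $0$ and derivative $(L,L')$.

If $d\leq m^2$, choose $L$ so that $v\otimes w\mapsto L(v)w$ is onto $\R^d$. This jet is curved, hence twisted. If $d>m^2$, choose $L$ so that the same map is injective. As $L'$ varies,
\[
v\otimes w\otimes w'\mapsto L'(L(v)w)w'
\]
is then an arbitrary linear map into $\R^d$. The tensors $v\otimes w\otimes w$ span a space of dimension $m^2(m+1)/2$. So twisted jets exist whenever $d\leq m^2+m^2(m+1)/2$, which is the stated range.

At each point $x$ where $U$ is differentiable, the map sending $\Lambda$ to the $1$-jet of $U+\Lambda$ at $x$ is an affine bijection. The set of $\Lambda$ that fail at $x$ is therefore null. The theorems of Rademacher and Fubini complete the proof.
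\end{proof}

\end{document}
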